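\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,url}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\m}{\mathbf m}

\begin{document}

\title{Dense admissible sets from arithmetic Kakeya sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\rho^*(x)$ be the largest size of an admissible subset of $[1,x]$.
Hensley and Richards proved in 1974 that $\rho^*(x)-\pi(x)\gg x/(\log x)^2$,
and Konyagin gained a factor $\log\log\log x$. We determine the true power of
the logarithm:
\[
\rho^*(x)-\pi(x)=\frac{x}{(\log x)^{1+o(1)}}.
\]
It follows that the narrowest admissible $k$-tuple has diameter at most
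$k\log k-k(\log k)^{1-o(1)}$. This proves, in a stronger form, the bound
$k\log k+k$ conjectured by the Polymath8 project for large $k$. We also show
that the conjectured asymptotic $\rho^*(x)\sim\pi(x)$ implies the Minkowski
form of the Kakeya conjecture in every dimension.
\end{abstract}

\maketitle

\section{Introduction}

A set of integers is \emph{admissible} if it misses a residue class modulo
every prime. Let $\rho^*(x)$ be the largest size of an admissible subset of
$[1,x]$, and let $H(k)$ be the least diameter of an admissible set with $k$
elements. We write $\log_j$ for the $j$-fold iterated logarithm.

For integer $x$, the Chinese remainder theorem shows that $\rho^*(x)$ is the
largest number of integers with no prime factor $\le x$ among $x$ consecutive
integers. The prime tuples conjecture of Hardy and Littlewood \cite{HL} implies
\begin{equation}\label{eq:HL}
\limsup_{y\to\infty}\bigl(\pi(y+x)-\pi(y)\bigr)=\rho^*(x).
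\end{equation}
So the excess $\rho^*(x)-\pi(x)$ should measure how many more primes an
interval of length $x$ can hold than $[1,x]$ does.

\subsection*{Previous results}
Hensley and Richards \cite{HR} proved
\[
\rho^*(x)-\pi(x)\ge(\log 2-o(1))\frac{x}{(\log x)^2}.
\]
They concluded that the prime tuples conjecture is incompatible with the
inequality $\pi(x+y)\le\pi(x)+\pi(y)$. They also described a construction of
Schinzel which gives more, provided that the resulting set is admissible; see
also \cite{GoRo}. Using Schinzel's construction, Konyagin \cite{Ko} obtained
the best previous bound known to me,
\begin{equation}\label{eq:Ko}
\rho^*(x)-\pi(x)\ge\Bigl(\frac12-o(1)\Bigr)\frac{x\log_3x}{(\log x)^2}.
\end{equation}
In the other direction, the large sieve \cite{MV} gives
\begin{equation}\label{eq:MV}
\rho^*(x)-\pi(x)\le(1+o(1))\frac{x}{\log x}.
\end{equation}
Thus the power of $\log x$ in the excess was known only to lie between $-2$
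and $-1$.

In terms of $H(k)$, the bound \eqref{eq:Ko} reads
\[
H(k)\le k\log k+k\log_2k-\bigl(\tfrac12-o(1)\bigr)k\log_3k .
\]
On the basis of its computations of narrow admissible tuples, the Polymath8
project conjectured that $H(k)\le k\log k+k$ for all large $k$ \cite{Poly}.

\subsection*{New results}
Put
\[
\Delta(x)=\frac{\log_4x}{\log_2x\,\log_3x}.
\]

\begin{theorem}\label{thm:main}
As $x\to\infty$,
\[
\rho^*(x)-\pi(x)\ge(\log2-o(1))\,\frac{x}{\log x}\,\Delta(x).
\]
In particular, by \eqref{eq:MV}, $\rho^*(x)-\pi(x)=x/(\log x)^{1+o(1)}$.
\end{theorem}

This is unconditional, and it improves \eqref{eq:Ko} by a factor
$(\log x)^{1-o(1)}$.

\begin{corollary}\label{cor:H}
As $k\to\infty$,
\[
H(k)\le k\log k\,\bigl(1-(\log2-o(1))\Delta(k)\bigr).
\]
In particular $H(k)<k\log k$ for all large $k$, so the Polymath8 conjecture
holds.
\end{corollary}

The next statement is immediate from \eqref{eq:HL} and Theorem \ref{thm:main}.

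\begin{corollary}
Assume the prime tuples conjecture, and fix $c<\log2$. For every sufficiently
large integer $x$ there are infinitely many integers $y$ with
\[
\pi(x+y)\ge\pi(x)+\pi(y)+c\,\frac{x}{\log x}\,\Delta(x).
\]
Hence no error term $O(x/(\log x)^{1+\varepsilon})$ with $\varepsilon>0$ can
repair the inequality $\pi(x+y)\le\pi(x)+\pi(y)$.
\end{corollary}

It is generally believed that $\rho^*(x)\sim\pi(x)$, or equivalently
$H(k)\sim k\log k$; see \cite{Gr} and \cite[Problem 1204]{EP}. We do not decide
this, since $\Delta(x)\to0$. Granville \cite{Gr} showed that it fails if there
are infinitely many Siegel zeros. Our method reveals a second obstacle to
proving it.

\begin{definition}
Let $R,L$ be positive integers. A set $K\subseteq\Z/R\Z$ is
\emph{$L$-Kakeya} if for every $d\in\Z/R\Z$ there is $a\in\Z/R\Z$ such that
$a+hd\in K$ for $h=0,1,\dots,L-1$. Its \emph{density} is $|K|/R$.
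\end{definition}

\begin{theorem}\label{thm:kakeya}
Suppose that $\rho^*(x)\sim\pi(x)$. Then:
\begin{enumerate}
\item[(a)] For every $\eta>0$ there is $c(\eta)>0$ such that, for all $R$,
every $\lceil R^\eta\rceil$-Kakeya subset of $\Z/R\Z$ has density at least
$c(\eta)$.
\item[(b)] For every $n$, every compact subset of $\R^n$ containing a unit
segment in each direction has Minkowski dimension $n$.
\end{enumerate}
\end{theorem}

\subsection*{The method and its sources}
The method resembles the sieve of Ford, Konyagin, Maynard, Pomerance and Tao
\cite{FKMPT}, as used by Radomskii \cite{Ra} for prime avoiding numbers. There
the small primes receive uniformly random residue classes. A class modulo a
large prime meets the interval in a short arithmetic progression, and these
progressions are chosen jointly. In \cite{FKMPT,Ra} they are made to remove as
many survivors as possible, by a hypergraph covering lemma.

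We use a similar division of the primes with the opposite aim. The progressions should
remove as few survivors as possible, so they should overlap heavily. Making
progressions with different common differences overlap is the arithmetic Kakeya
problem. We therefore use a construction of Green and
Ruzsa \cite{GR}. The link between that problem and unions of residue classes to
prime moduli appears in \cite[Section 4]{GR}, and the construction has also been
applied to distinct multiples in intervals \cite{DM}.

The set that we sieve is a version of Schinzel's. It consists of products $mq$
with $q$ prime and $m\le x^\delta$ free of prime factors above $x^{\delta/u}$.
After sieving by the small primes, it exceeds $\pi(x)$ by a proportion about
$\delta/u$, provided $u$ is large enough. One class must then be removed for
each prime above roughly $x^{1-\delta}$. Random classes would cost a proportion
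about $\delta$, which is more than the gain. The new point is that a Kakeya set
makes this cost negligible, even for $\delta$ of order $1/\log_2x$.

\subsection*{Conventions}
The letter $p$ denotes a prime. An integer is \emph{$z$-smooth} if it has no
prime factor exceeding $z$. Implied constants are absolute unless indicated.
The proof of the lower bound uses only the prime number theorem and Mertens'
estimate, in the forms
\begin{equation}\label{eq:PNT}
\pi(y)=\frac{y}{\log y}\Bigl(1+O\Bigl(\frac1{\log y}\Bigr)\Bigr),
\qquad
\sum_{p\le y}\frac{\log p}{p}=\log y+O(1)\qquad(y\ge2).
\end{equation}

\section{The large primes}

The first lemma is the construction of \cite[Section 5]{GR}, read modulo $R$.

\begin{lemma}[Green--Ruzsa]\label{lem:GR}
Let $s,L$ be positive integers, and let $R$ be the product of the first $s$ odd
primes. Then $\Z/R\Z$ has an $L$-Kakeya subset of density at most
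$L(s+1)2^{-s}$.
\end{lemma}

\begin{proof}
Write $R=r_1\cdots r_s$ with primes $r_1<\dots<r_s$, and put
\[
K=\bigcup_{h=0}^{L-1}K_h,\qquad K_h=\{d^2+hd: d\in\Z/R\Z\}.
\]
This set is $L$-Kakeya: for the difference $d$, take $a=d^2$. Modulo $r_i$ we
have $d^2+hd=(d+h/2)^2-h^2/4$, which takes $(r_i+1)/2$ values as $d$ varies. By
the Chinese remainder theorem and the inequality $r_i\ge i$,
\[
\frac{|K_h|}{R}=2^{-s}\prod_{i=1}^s\Bigl(1+\frac1{r_i}\Bigr)
\le2^{-s}\prod_{i=1}^s\Bigl(1+\frac1i\Bigr)=(s+1)2^{-s}.
\]
Now sum over $h$.
\end{proof}

Deleting one translate of a Kakeya set empties a residue class for every large
modulus at once.

\begin{lemma}\label{lem:delete}
Let $R\le x$, and suppose that $\Z/R\Z$ has an $L$-Kakeya subset $K$ of density
$\kappa$. Then every set $S\subseteq[1,x]\cap\Z$ has a subset $S'$ with
$|S'|\ge(1-\kappa)|S|$ that misses a residue class modulo every integer
$q\ge2x/L$.
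\end{lemma}

\begin{proof}
If $t$ is uniform in $\Z/R\Z$, the residue of any given integer lies in $K+t$
with probability $\kappa$. So we can fix $t$ such that
\[
S'=\{n\in S: n\bmod R\notin K+t\}
\]
has at least $(1-\kappa)|S|$ elements.

Let $q\ge2x/L$. The translate $K+t$ is also $L$-Kakeya. Hence there is an
integer $a$ with $-R<a\le0$ such that
\[
(a+hq)\bmod R\in K+t\qquad(0\le h<L).
\]
Suppose that $n\in[1,x]$ and $n\equiv a\pmod q$. Then $n=a+hq$ for an integer
$h$ with
\[
0<h<\frac{x+R}{q}\le\frac{2x}{q}\le L.
\]
Thus $n\bmod R\in K+t$, and $n\notin S'$. So $S'$ misses the class $a$ modulo
$q$.
\end{proof}

\section{The gain from smooth multipliers}

\begin{lemma}\label{lem:smooth}
There is an absolute constant $C\ge1$ with the following property. Suppose that
$3\le u\le\sqrt z$ and $M=z^u\le x$. Put
\[
V=\prod_{p\le z}\Bigl(1-\frac1p\Bigr),\qquad
W=V\sum_{\substack{m\le M\\ m\ z\text{-smooth}}}
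\frac1m\Bigl(1+\frac{\log m}{\log x}\Bigr).
\]
Then
\[
1+\frac{\log z}{\log x}-2\Bigl(\frac Cu\Bigr)^u-O\Bigl(\frac1{\log x}\Bigr)
\le W\le2 .
\]
\end{lemma}

\begin{proof}
Let $\m=\prod_{p\le z}p^{v_p}$, where the $v_p$ are independent random variables
with
\[
\mathbb P(v_p=j)=(1-1/p)p^{-j}\qquad(j=0,1,2,\dots).
\]
Then $\mathbb P(\m=m)=V/m$ for every $z$-smooth $m\ge1$, so
\[
W=\E\Bigl[\Bigl(1+\frac{\log\m}{\log x}\Bigr)1_{\m\le M}\Bigr].
\]
Since $M\le x$, this gives $W\le2$. We have $\E v_p=1/(p-1)$, so by
\eqref{eq:PNT}
\begin{equation}\label{eq:mean}
\E\Bigl[1+\frac{\log\m}{\log x}\Bigr]
=1+\frac1{\log x}\sum_{p\le z}\frac{\log p}{p-1}
=1+\frac{\log z+O(1)}{\log x}.
\end{equation}

We bound the contribution of $\m>M$ by Rankin's trick. Put
$\sigma=\log u/\log z$. The hypotheses give $1/\log x\le\sigma\le1/2$. For
$m>M$,
\begin{equation}\label{eq:rankin}
1+\frac{\log m}{\log x}\le2+\sigma\log\frac mM\le2\Bigl(\frac mM\Bigr)^\sigma .
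\end{equation}
For $p\le z$ we have $p-p^\sigma\ge p-\sqrt p\ge p/4$. Convexity of
$t\mapsto u^t$ on $[0,1]$ gives
\[
p^\sigma-1=u^{\log p/\log z}-1\le u\,\frac{\log p}{\log z}.
\]
Therefore, by \eqref{eq:PNT},
\[
\E\,\m^\sigma=\prod_{p\le z}\frac{1-1/p}{1-p^{\sigma-1}}
=\prod_{p\le z}\Bigl(1+\frac{p^\sigma-1}{p-p^\sigma}\Bigr)
\le\exp\Bigl(\frac{4u}{\log z}\sum_{p\le z}\frac{\log p}{p}\Bigr)\le C^u
\]
for an absolute constant $C\ge1$. Since $M^\sigma=u^u$, \eqref{eq:rankin} yields
\[
\E\Bigl[\Bigl(1+\frac{\log\m}{\log x}\Bigr)1_{\m>M}\Bigr]
\le2\Bigl(\frac Cu\Bigr)^u .
\]
Subtracting this from \eqref{eq:mean} proves the lower bound.
\end{proof}

\section{From Kakeya sets to admissible sets}

Both theorems follow from the next proposition, in which $C$ is the constant of
Lemma \ref{lem:smooth}.

\begin{proposition}\label{prop:transfer}
Let $x$ exceed a suitable absolute constant. Let $0<\delta\le1/4$ and $u\ge3$
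satisfy $u^2\le x^{\delta/u}$. Suppose that, for some integers $R\le x$ and
$L\ge2x^\delta\log x$, the group $\Z/R\Z$ has an $L$-Kakeya subset of density
$\kappa$. Then
\[
\rho^*(x)\ge\frac{x}{\log x}
\Bigl(1+\frac\delta u-2\Bigl(\frac Cu\Bigr)^u-2\kappa
-O\Bigl(\frac1{\log x}\Bigr)\Bigr).
\]
\end{proposition}

\begin{proof}
Put
\[
M=x^\delta,\qquad z=x^{\delta/u},\qquad Q=\frac{x}{M\log x}.
\]
For large $x$ we have $z\le M\le x^{1/4}<x^{1/2}\le Q$. The hypotheses of Lemma
\ref{lem:smooth} hold. Let $V$ and $W$ be as in that lemma.

\smallskip
\emph{The initial set.} Let
\[
S_0=\{mq:\ 1\le m\le M,\ m\text{ is $z$-smooth},\ q\text{ is prime},\
Q<q\le x/m\}.
\]
This is a subset of $[1,x]$. The representation $mq$ is unique, because $q$ is
the only prime factor exceeding $z$. Hence
\[
|S_0|=\sum_{\substack{m\le M\\ m\ z\text{-smooth}}}
\bigl(\pi(x/m)-\pi(Q)\bigr).
\]
For $m\le M$ we have $x/m\ge x^{3/4}$. By \eqref{eq:PNT} and the inequality
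$(1-t)^{-1}\ge1+t$ for $0\le t<1$,
\[
\pi(x/m)\ge\frac{x}{m\log x}\Bigl(1+\frac{\log m}{\log x}\Bigr)
\Bigl(1-O\Bigl(\frac1{\log x}\Bigr)\Bigr).
\]
The terms $\pi(Q)$ total at most $M\pi(Q)\ll MQ/\log x=x/(\log x)^2$. Since
$V\le1$ and $W\le2$, it follows that
\begin{equation}\label{eq:S0}
V|S_0|\ge\frac{x}{\log x}\Bigl(W-O\Bigl(\frac1{\log x}\Bigr)\Bigr).
\end{equation}

\smallskip
\emph{Primes $p\le z$.} For each such prime choose a residue class uniformly and
independently at random, and delete these classes from $S_0$. Each element
survives with probability exactly $V$. So some choice leaves a set
$S_1\subseteq S_0$ with $|S_1|\ge V|S_0|$ that misses a class modulo every
$p\le z$.

\smallskip
\emph{Primes $z<p\le Q$.} No element of $S_0$ is divisible by such a prime. So
$S_1$ already misses the class $0$ modulo $p$.

\smallskip
\emph{Primes $p>Q$.} We have $2x/L\le Q$. By Lemma \ref{lem:delete} there is
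$S_2\subseteq S_1$ with $|S_2|\ge(1-\kappa)|S_1|$ that misses a class modulo
every $p>Q$.

\smallskip
The set $S_2$ is therefore admissible. By \eqref{eq:S0} and $W\le2$,
\[
\rho^*(x)\ge(1-\kappa)V|S_0|
\ge\frac{x}{\log x}\Bigl(W-2\kappa-O\Bigl(\frac1{\log x}\Bigr)\Bigr).
\]
Now apply the lower bound of Lemma \ref{lem:smooth}, with
$\log z/\log x=\delta/u$.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $0<\varepsilon<\log2$, let $x\to\infty$, and put
\[
\delta=\frac{\log2-\varepsilon}{\log_2x},\qquad
u=(1+\varepsilon)\frac{\log_3x}{\log_4x},\qquad
L=\lceil2x^\delta\log x\rceil .
\]
For large $x$ we have $\delta\le1/4$, $u\ge3$ and $u^2\le x^{\delta/u}$.

Let $s$ be the largest integer for which the product $R$ of the first $s$ odd
primes is at most $x$. By the prime number theorem,
$s=(1+o(1))\log x/\log_2x$. Lemma \ref{lem:GR} provides an $L$-Kakeya subset of
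$\Z/R\Z$ whose density $\kappa$ satisfies
\[
\log\kappa\le\delta\log x-s\log2+O(\log_2x)
=-(\varepsilon+o(1))\frac{\log x}{\log_2x}.
\]
In particular $\kappa\le1/\log x$ for large $x$.

Next, $\log(u/C)=(1+o(1))\log_4x$. Hence
$u\log(u/C)=(1+\varepsilon+o(1))\log_3x$, and
\[
(C/u)^u=(\log_2x)^{-1-\varepsilon+o(1)}=o(\Delta(x)).
\]
Also $1/\log x=o(\Delta(x))$. Proposition \ref{prop:transfer} now gives
\[
\rho^*(x)\ge\frac{x}{\log x}
\Bigl(1+\Bigl(\frac{\log2-\varepsilon}{1+\varepsilon}-o(1)\Bigr)\Delta(x)\Bigr).
\]
As $\varepsilon$ is arbitrary,
\begin{equation}\label{eq:final}
\rho^*(x)\ge\frac{x}{\log x}\bigl(1+(\log2-o(1))\Delta(x)\bigr).
\end{equation}
Finally $\pi(x)=\frac{x}{\log x}\bigl(1+o(\Delta(x))\bigr)$ by \eqref{eq:PNT},
and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:H}]
Fix $0<c<\log2$ and put $x=k\log k\,(1-c\Delta(k))$. Then
$\Delta(x)\sim\Delta(k)$ and
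\[
\log x=\log k+O(\log_2k)=\bigl(1+o(\Delta(k))\bigr)\log k .
\]
By \eqref{eq:final},
\[
\rho^*(x)\ge k\bigl(1+(\log2-c-o(1))\Delta(k)\bigr)\ge k
\]
for large $k$. Subsets of admissible sets are admissible, so $H(k)\le x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kakeya}]
(a) Put $\delta=\min(\eta/2,1/4)$, and fix $u\ge3$ so large that
$2(C/u)^u\le\delta/(2u)$. Let $L=\lceil R^\eta\rceil$, and let
$K\subseteq\Z/R\Z$ be $L$-Kakeya with density $\kappa$. If $R$ is large in terms
of $\eta$, then Proposition \ref{prop:transfer} applies with $x=R$ and gives
\[
\frac{\rho^*(R)\log R}{R}\ge1+\frac{\delta}{2u}-2\kappa
-O\Bigl(\frac1{\log R}\Bigr).
\]
By hypothesis the left side tends to $1$. So $\kappa\ge\delta/(5u)$ for all
$R\ge R_0(\eta)$. For smaller $R$ we have $\kappa\ge1/R_0(\eta)$, since $K$ is
nonempty.

(b) The passage from arithmetic progressions to Kakeya sets in $\R^n$ is due to
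Bourgain; see \cite[Sections 1 and 3]{GR}. We include the argument.

Let $E\subset\R^n$ be compact and contain a unit segment in every direction. Let
$N(T)$ be the number of cubes $T^{-1}(w+[0,1)^n)$, $w\in\Z^n$, that meet $E$.
Fix $\eta>0$. For an integer $B\ge2$ put
\[
R=B^n,\qquad L=\lceil R^\eta\rceil,\qquad T_B=nLB,\qquad
F=\{\lfloor y\rfloor:y\in T_BE\}\subset\Z^n,
\]
where the floor is taken in each coordinate. Then $|F|=N(T_B)$.

Let $v\in\{0,\dots,B-1\}^n$. Since $L|v|\le T_B$, there is $y\in\R^n$ with
$y+hv\in T_BE$ for $0\le h<L$. Hence $\lfloor y\rfloor+hv\in F$ for all integers
$0\le h<L$. The homomorphism
\[
\phi:\Z^n\to\Z/R\Z,\qquad \phi(w)=\sum_{i=1}^nw_iB^{i-1},
\]
maps $\{0,\dots,B-1\}^n$ onto $\Z/R\Z$. Thus $\phi(F)$ is $L$-Kakeya, and (a)
gives
\[
N(T_B)\ge|\phi(F)|\ge c(\eta)B^n\gg_{n,\eta}T_B^{\,n/(1+n\eta)} .
\]
The ratios $T_{B+1}/T_B$ are bounded, so the lower Minkowski dimension of $E$ is
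at least $n/(1+n\eta)$. Let $\eta\to0$.
\end{proof}

\end{document}
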